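\documentclass[a4paper,11pt]{article}
\usepackage[margin=1.15in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmq}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\Q}{\mathbb Q}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\bP}{\mathbf P}
\newcommand{\bE}{\mathbf E}
\newcommand{\D}{\mathsf D}
\newcommand{\sJ}{\mathsf J}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{Large deviations from the hydrodynamic limit\\ in the presence of hidden phases}
\author{Claude}
\date{Autonomous unpublished manuscript}
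\maketitle

\begin{abstract}
We study the symmetric exclusion process in dimension $d\ge2$ with jump rates that are local functions of an Ising field evolving under Glauber dynamics. This is a reversible, finite-range system with one conserved quantity. We prove a full pathwise large deviation principle for its density and current at every temperature. Below the critical temperature the rate function is in general not the one of macroscopic fluctuation theory, and does not have the gradient flow form. Its Lagrangian is a minimum over laminates of the two pure phases, and it vanishes on infinitely many trajectories, although the hydrodynamic limit in a pure phase is an ordinary heat equation.
\end{abstract}

\section*{Introduction}

This paper is about the form taken by the large deviation rate function of a reversible diffusive system.

Since [JKO], many diffusion equations have been understood as gradient flows of an entropy. Such flows are the zeros of a nonnegative functional, the sum of an entropy difference, a kinetic term and a slope term [AGS]. That functional is closely tied to the large deviations of the underlying particles [ADPZ]. Building on [Ma] and [S], Fathi [Fa] related large deviations for sequences of reversible diffusions to the Gamma-convergence of these functionals. He expected the limit to be once more the functional of a gradient flow, and asked how the picture extends to discrete particle systems; see [FS] for the hydrodynamic limit of simple exclusion.

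Macroscopic fluctuation theory [BDGJL] makes the same prediction. If the hydrodynamic current is $-A\nabla\rho$ and the mobility is $\Sigma$, a density $\rho$ and a current $j$ should have the cost
\begin{equation}\tag{MFT}
\frac14\int_0^T\!\!\int (j+A\nabla\rho)\cdot\Sigma^{-1}(j+A\nabla\rho)\,du\,dt .
\end{equation}
This has been confirmed for gradient models [DV], [KOV] and for non-gradient ones [Q], [BFG]. These proofs concern product measures or, as in [VY], Gibbs measures with strong mixing. In all of them the density determines the local equilibrium state. That is no longer so when a symmetry is broken, since two phases can then have the same density and different conductivities. We call such phases hidden.

We determine the large deviations of a system with hidden phases: the exclusion process with conductances that depend on a dynamical Ising field. It is a discrete and dynamical relative of the random conductance model of [Fa]. The hydrodynamic limit of exclusion in a prescribed dynamical environment was obtained in [RSS]. Here the environment is part of the Markov process and may deviate as well. Each Ising phase has a diffusion matrix, $A_+$ or $A_-$. Our main result, Theorem \ref{main}, says that at every temperature and in every dimension $d\ge 2$ the cost is
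\[
\frac14\int_0^T\!\!\int \min_{A\in\mathcal A}\ \frac{(j+A\nabla\rho)\cdot A^{-1}(j+A\nabla\rho)}{\rho(1-\rho)}\,du\,dt ,
\]
where $\mathcal A$ is the set of effective matrices of layered mixtures of the two phases. Thus (MFT) holds when $A_+=A_-$ and fails otherwise. As far as we know, this is the first proof of such a failure for a translation invariant, finite-range, reversible lattice gas with bounded and nondegenerate rates, and the first identification of the rate function that replaces (MFT).

The reason is that the medium can arrange its phases in any macroscopic pattern, and change that pattern, at a cost negligible compared with the volume. Little is known about the motion of Ising interfaces, and we do not need to know it. We use instead a pointwise lower bound on the transition kernel of Glauber dynamics (Theorem \ref{kernel}), which may be of independent interest.

Several ingredients are borrowed. Laminates and the use of the div--curl lemma to bound composites go back to Murat and Tartar [MT]. Static functionals of the above type were relaxed by Kohn and Vogelius [KV], and div--curl Young measures appear in [Pe]. We describe parabolic homogenization through gradient--flux pairs, as in [ABM]. Trial functions built from block phase labels were used for Glauber dynamics in [BM]. The driven particle system is controlled by the relative entropy method of [Y], with a computation taken from [JM]. Finally, Gamma-limits of dissipation functionals that do not split into a kinetic term and a slope term were found for wiggly energies in [DFM].

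\tableofcontents

\section*{Notations}

\begin{itemize}
\item $\T^d=\R^d/\Z^d$ and $\T_N=(\Z/N\Z)^d$. The bond $b=(x,i)$ joins $x$ to $y=x+e_i$. A lattice vector field is a function of the bonds.
\item $\D_if(x)=f(x+e_i)-f(x)$ and $\D\!\cdot\! k(x)=\sum_i(k_i(x)-k_i(x-e_i))$. The divergence of a matrix is taken row by row, so $\D\!\cdot\!(\D\!\cdot\! S)=0$ for antisymmetric $S$. The continuum operators are $\nabla$ and $\dv$.
\item $t$ is the macroscopic time and $\tau=N^2t$ the microscopic time. A lattice function $f(t,x)$ is identified with $f(t,\lfloor Nu\rfloor)$. Unless stated otherwise, $\int f$ and $\|f\|_r$ refer to $[0,T]\times\T^d$.
\item $H(P;Q)$ is the relative entropy, $\Psi(r)=r\log r-r+1$ and $\chi(r)=r(1-r)$.
\item For $z=(p,j)\in\R^{2d}$ and a symmetric positive definite matrix $A$,
\[
q(z)=p\cdot j,\qquad L_A(z)=\tfrac14(j+Ap)\cdot A^{-1}(j+Ap).
\]
Note that $L_A(p,j)-q(p,j)=L_A(p,-j)\ge0$.
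\item $C$ and $c$ are positive constants that do not depend on $N$. Their values are not tracked.
\end{itemize}

\section{Framework and Method}

\subsection{The model}

Fix $d\ge2$, $\beta\ge0$ and $T>0$. Let $\mu_N(\sigma)\propto\exp(\beta\sum_b\sigma_x\sigma_y)$ be the Ising measure on $\{\pm1\}^{\T_N}$. Let $\mu^\pm$ be the plus and minus states on $\Z^d$, and $m_*=\mu^+(\sigma_0)$. These two states differ exactly when $\beta>\beta_c$. We shall use the theorem of Bodineau and Raoufi [B2], [R]: \emph{for every $\beta$, every translation invariant Gibbs measure is a convex combination of $\mu^+$ and $\mu^-$.}

Let $a_1,\dots,a_d$ be positive functions of finitely many spins, and set $a_{(x,i)}(\sigma)=a_i(\sigma_{x+\cdot})$. We consider the Markov process on $\{\pm1\}^{\T_N}\times\{0,1\}^{\T_N}$ with generator
\begin{equation}\label{gen}
N^2\sum_xc_x(\sigma)\big[F(\sigma^x,\eta)-F(\sigma,\eta)\big]+N^2\sum_ba_b(\sigma)\big[F(\sigma,\eta^b)-F(\sigma,\eta)\big].
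\end{equation}
Here $\sigma^x$ is $\sigma$ with the spin at $x$ flipped, $\eta^b$ is $\eta$ with the two ends of $b$ exchanged, and $c_x(\sigma)=(1+\exp(2\beta\sigma_x\sum_{y\sim x}\sigma_y))^{-1}$ is the heat bath rate. The process is reversible for the product of $\mu_N$ with any Bernoulli measure.

The initial law of the spins is arbitrary and may depend on $N$. The initial occupation variables are independent of the spins and of each other, with means $\bar\rho(x/N)$, where $\bar\rho:\T^d\to(0,1)$ is continuous. We write $\Q_N$ for the law of the process, $\Q_N^{\rm sp}$ for the law of the spin trajectory, and $\Q^\sigma_N$ for the law of the particles given the spin trajectory $\sigma$. The spins are autonomous, so $\Q_N^\sigma$ is an exclusion process with time-dependent conductances.

Let $J_b(t)$ be the net number of jumps from $x$ to $y$ across $b=(x,i)$ up to time $t$. The empirical density and current are
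\[
\pi^N_t(u)=\eta_{\lfloor Nu\rfloor}(t),\qquad J^N_t=N^{-d-1}\sum_{b=(x,i)}J_b(t)\,e_i\,\delta_{x/N}.
\]
Densities are measurable maps $\T^d\to[0,1]$, and currents are $\R^d$-valued formal Fourier series. Both are given the topology of convergence of each Fourier coefficient, which for densities is the weak topology. We regard $X^N=(\pi^N,J^N)$ as an element of the corresponding Skorokhod space $\mathcal X$.

\subsection{Effective matrices and laminates}

Let $\Omega=D(\R;\{\pm1\}^{\Z^d})$, with space-time shifts $\vartheta_{\tau,x}$. Let $\bP_\pm$ be the law of the stationary heat bath dynamics in the state $\mu^\pm$, in microscopic time. Both laws are invariant under time reversal and ergodic under the shifts. We write $a(\omega)$ for the diagonal matrix with entries $a_i(\omega_0)$.

Let $\mathcal C$ be the algebra generated by the functions $\omega\mapsto\int\phi(\tau)f(\omega_\tau)d\tau$, with $\phi\in C_c^\infty(\R)$ and $f$ local. The operators $\partial_\tau$ and $\D$ act on $\mathcal C$ through the shifts. An \emph{elementary corrector} is a pair
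\begin{equation}\label{Gamma}
(U,k)=\Gamma(h,S):=\big(\D(\D\!\cdot\! h),\ -\partial_\tau h+\D\!\cdot\! S\big),
\end{equation}
where $h$ is a vector and $S$ an antisymmetric matrix, with entries in $\mathcal C$. Adding $\D\!\cdot\! h$ to a density and $k$ to its current preserves the continuity equation. We define symmetric matrices $A_\pm$ by
\begin{equation}\label{Apm}
p\cdot A_\pm p=\inf_{(U,k)}\ \bE_\pm\big[(p+U)\cdot a(p+U)+k\cdot a^{-1}k\big],
\end{equation}
where the infimum runs over elementary correctors. We abbreviate $L_{A_\pm}$ to $L_\pm$.

\begin{defn}
Let $\Delta=A_+-A_-$. For $\theta\in[0,1]$ and a unit vector $n$, the laminate with proportion $\theta$ and normal $n$ is
\[
A(\theta,n)=\theta A_++(1-\theta)A_--\theta(1-\theta)\frac{\Delta n\otimes\Delta n}{n\cdot((1-\theta)A_++\theta A_-)n}.
\]
We denote by $\mathcal A$ the compact set of these matrices, and put $L(p,j)=\min_{A\in\mathcal A}L_A(p,j)$.
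\end{defn}

\subsection{Large deviations}

A path $X=(\rho,J)$ is \emph{admissible} if $\rho\in L^2(0,T;H^1(\T^d))$, if $J_t=\int_0^tj\,dt'$ for some $j\in L^2$, and if $\rho_t=\rho_0-\dv J_t$ for all $t$. For such a path we set
\begin{gather*}
I(X)=I_0(\rho_0)+\int\frac{L(\nabla\rho,j)}{\chi(\rho)},\\
I_0(\rho_0)=\int_{\T^d}\Big(\rho_0\log\frac{\rho_0}{\bar\rho}+(1-\rho_0)\log\frac{1-\rho_0}{1-\bar\rho}\Big)du,
\end{gather*}
with $0/0=0$. For other paths, $I(X)=+\infty$.

\begin{thm}\label{main}
For every $d\ge2$, every $\beta\ge0$ and every initial law of the spins, $X^N$ satisfies a large deviation principle in $\mathcal X$ with speed $N^d$ and good rate function $I$.
\end{thm}

If $A_+=A_-$, and in particular if $\beta\le\beta_c$, this is (MFT) with $\Sigma=\chi(\rho)A_+$. To describe the other case, let $X^\pm$ be the solution of $\partial_t\rho=\dv(A_\pm\nabla\rho)$, $\rho_0=\bar\rho$, together with its current $j=-A_\pm\nabla\rho$.

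\begin{cor}\label{cor}
Let $\beta>\beta_c$, and start with all spins equal to $+1$.

(i) $X^N$ converges in probability to $X^+$.

(ii) The function $I$ vanishes on every admissible path with $\rho_0=\bar\rho$ and $j=-A(t,u)\nabla\rho$, where $A(t,u)$ is any measurable function with values in $\mathcal A$. In particular, every neighbourhood of $X^-$ has probability $e^{-o(N^d)}$. If $\Delta\nabla\bar\rho\not\equiv0$, then $X^-\ne X^+$, so the upper bound predicted by (MFT) is false whatever the mobility.

(iii) If $a_i(\sigma)=1+\kappa(\sigma_0+\sigma_{e_i})/2$ with $0<\kappa\le m_*$, then $A_\pm=\alpha_\pm{\rm Id}$ with $\alpha_+>\alpha_-$.

(iv) Suppose that $A_\pm=\alpha_\pm{\rm Id}$ with $\alpha_+>\alpha_-$. Let $\overline\alpha$ and $\underline\alpha$ be the arithmetic and harmonic means of $\alpha_+,\alpha_-$ with weights $\theta,1-\theta$, and let $\hat\jmath=j/\sqrt{\overline\alpha\,\underline\alpha}$. Then
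\begin{equation}\label{explicit}
L(p,j)=\frac1{16}\min_{\theta\in[0,1]}\Big[(\sqrt{\overline\alpha}+\sqrt{\underline\alpha})\,|p+\hat\jmath|-(\sqrt{\overline\alpha}-\sqrt{\underline\alpha})\,|p-\hat\jmath|\Big]^2 .
\end{equation}
The zero set of $L$ contains a neighbourhood of $(p,-\alpha p)$ for every $p\ne0$ and every $\alpha\in(\alpha_-,\alpha_+)$.
\end{cor}

\begin{rmq}
One part of the gradient flow structure survives. We have
\[
L(p,j)=\tfrac12\,p\cdot j+\tfrac14\min_{A\in\mathcal A}\big(p\cdot Ap+j\cdot A^{-1}j\big),
\]
and for smooth paths $\int\nabla\rho\cdot j/\chi(\rho)$ is the entropy difference between times $0$ and $T$. The second term, however, cannot in general be written as $\mathcal R(j)+\mathcal R^*(-p/2)$ with $\mathcal R$ convex and $\mathcal R^*$ its Legendre transform. If it could, the zero set of $L$ would be the graph of a monotone map, and would have empty interior, contrary to (iv).
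\end{rmq}

\begin{rmq}
The two phases may be exchanged by a symmetry of the whole model. Take $d=2$, $a_1=1+\kappa(\sigma_0+\sigma_{e_1})/2$ and $a_2=1-\kappa(\sigma_0+\sigma_{e_2})/2$. This nematic model is invariant under a quarter turn combined with a spin flip. The bounds used for (iii) give $A_+\ne A_-$ when $0<\kappa\le m_*$.
\end{rmq}

\subsection{The method}

As in [Ma] and [Fa], we compute the Gamma-limit of the relative entropy at Dirac masses. There is a lower bound to prove and a recovery sequence to build.

For the lower bound, we show that on the scale $N^d$ the medium cannot leave local equilibrium. We then freeze its trajectory, after which the mean density and the mean current solve a linear equation. Correctors replace the conductances by $A_\pm$ within each phase. Compensated compactness shows that no arrangement of the phases in space and time does better than a laminate.

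For the recovery sequence, the medium must be able to follow any prescribed pattern of phases at cost $o(N^d)$. The main point is the following estimate. It says that, at the order of the volume, the cost of reaching a configuration is at most its equilibrium cost, wherever one starts.

\begin{thm}\label{kernel}
Let $P^N_\tau$ be the transition kernel of the heat bath dynamics on $\T_N$, in microscopic time. For every $\beta\ge0$ and $\delta>0$ there are $\tau_0$ and $N_0$ such that
\[
P^N_\tau(\sigma,\sigma')\ge e^{-\delta N^d}\mu_N(\sigma')\qquad\text{for all }\sigma,\sigma',\ \tau\ge\tau_0,\ N\ge N_0 .
\]
\end{thm}

The time $\tau_0$ does not depend on $N$, although for $\beta>\beta_c$ the mixing time is exponential in $N^{d-1}$.

\subsection{Some questions}

\begin{itemize}
\item The zeros of $I$ should be told apart at the speed $N^{d-1}$, by a rate function involving the motion of interfaces. We prove nothing at that speed.
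\item Our proof of Theorem \ref{kernel} uses attractiveness. Does the statement hold for every finite-range interaction?
\item In (\ref{gen}) the particles do not act on the medium. Does the same formula hold for a Kawasaki dynamics whose own Gibbs measures have striped phases?
\end{itemize}

\section{Proof of Theorem \ref{kernel} and control of the medium}

\subsection{Proof of Theorem \ref{kernel}}

We use the monotone coupling. Each site has a rate one Poisson clock with independent uniform marks. At a ring, the spin becomes $+1$ if the mark is below the conditional probability of $+1$. That probability is increasing in the neighbouring spins and is at least some $c_0>0$. All trajectories lie between $\sigma^-_\tau$ and $\sigma^+_\tau$, which start from the two constant configurations. Put $M(\sigma)=N^{-d}\sum_x\sigma_x$ and fix $\eps\in(0,1)$.

\smallskip\noindent\emph{Step 1: the upper trajectory.}
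Freeze to $+1$ the spins on the walls of a grid of large fixed mesh. This increases $\sigma^+_\tau$ and makes the cells of the grid independent. Choose the mesh so that the walls occupy a fraction at most $\eps/8$ of the sites, and so that the equilibrium mean magnetization of a cell is at most $m_*+\eps/4$. For $\tau\ge\tau(\eps)$, the mean magnetization of a cell at time $\tau$ is at most $m_*+\eps/2$. Hoeffding's inequality gives $c(\eps)>0$, independent of $\tau\ge\tau(\eps)$, such that for large $N$
\begin{equation}\label{top}
\PP\big(M(\sigma^+_\tau)>m_*+\eps\big)\le e^{-c(\eps)N^d}.
\end{equation}

\noindent\emph{Step 2: the lower trajectory.}
For a box $B$ of side $\ell$, let $E_B$ be the event that the average spin in $B$ is at least $m_*-\eps/2$. For large $\ell$ we have $\mu^+(E_B)\ge1/2$. Changing the boundary condition of $B$ gives $\mu^-(E_B)\ge e^{-C\ell^{d-1}}$.

On $\Z^d$ the lower trajectory converges in law to $\mu^-$ as $\tau\to\infty$. At a fixed time, the dynamics on $\T_N$ converges locally to the one on $\Z^d$. So we can fix $\tau\ge\tau(\eps)$, depending on $\ell$, such that $\PP(\sigma^-_\tau\in E_B)\ge\frac12e^{-C\ell^{d-1}}$ for large $N$.

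By Harris' theorem [Li, Theorem II.2.14], an attractive spin system started from a deterministic configuration has positive correlations at all times. The events $E_B$ are increasing. Tiling all but $O(\ell N^{d-1})$ sites with such boxes, we obtain
\begin{equation}\label{bottom}
\PP\big(M(\sigma^-_\tau)\ge m_*-\eps\big)\ge e^{-CN^d/\ell}.
\end{equation}
We choose $\ell$ so that $C/\ell\le\min(\eps,c(\eps)/2)$.

\smallskip\noindent\emph{Step 3: coalescence.}
By (\ref{top}) and (\ref{bottom}), with probability at least $\frac12e^{-\eps N^d}$ the set $V$ where $\sigma_\tau^+$ and $\sigma^-_\tau$ differ has at most $\eps N^d$ sites. Suppose that, during the next unit of time, each site of $V$ rings exactly once with a mark below $c_0$, and no site of the outer boundary of $V$ rings. Then the two trajectories agree at time $\tau+1$. This has conditional probability at least $e^{-C|V|}$.

Let $g(\zeta)$ be the probability that $\sigma^+_{\tau+1}=\sigma^-_{\tau+1}=\zeta$. We have shown that $\sum_\zeta g(\zeta)\ge e^{-C\eps N^d}$. Moreover $P^N_{\tau+1}(\sigma,\zeta)\ge g(\zeta)$ for every $\sigma$.

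\smallskip\noindent\emph{Step 4: reversibility.}
By detailed balance and the Cauchy--Schwarz inequality,
\[
\frac{P^N_{2\tau+2}(\sigma,\sigma')}{\mu_N(\sigma')}=\sum_\zeta\frac{P^N_{\tau+1}(\sigma,\zeta)P^N_{\tau+1}(\sigma',\zeta)}{\mu_N(\zeta)}\ge\Big(\sum_\zeta g(\zeta)\Big)^2\ge e^{-2C\eps N^d}.
\]
The constant $C$ does not depend on $\eps$. The bound extends to later times by the Markov property. \qed

\subsection{Local equilibrium}

We extend a spin trajectory periodically in space, and by constants outside $[0,T]$, and view it in microscopic time as an element of $\Omega$. Its empirical field is
\[
R_N(\sigma)=\frac1T\int\delta_{\vartheta_{N^2t,\lfloor Nu\rfloor}\sigma}\,dt\,du .
\]
Let $\mathcal S$ be the set of convex combinations of $\bP_+$ and $\bP_-$, and let $\dist$ be a metric for weak convergence. An \emph{observable} is a bounded measurable function $G$ on $\Omega$ that is continuous almost everywhere for both $\bP_\pm$. We write $G^N(t,x)=G(\vartheta_{N^2t,x}\sigma)$. Elements of $\mathcal C$ and local functions of $\omega_0$ are observables.

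\begin{prop}\label{loceq}
(i) If $H(\PP_N;\Q^{\rm sp}_N)\le CN^d$, then $\dist(R_N,\mathcal S)\to0$ in $\PP_N$-probability.

(ii) There are sets $\mathcal G_N$ of spin trajectories such that $\sup_{\sigma\in\mathcal G_N}\dist(R_N(\sigma),\mathcal S)\to0$ and $N^{-d}\log\Q_N^{\rm sp}(\mathcal G_N^c)\to-\infty$.
\end{prop}

\begin{proof}
By Girsanov's theorem, under $\PP_N$ the spin at $x$ flips with a predictable intensity $r_x$, and
\[
\sum_x\EE_N\int_0^{N^2T}c_x\Psi(r_x/c_x)\,d\tau\le CN^d .
\]
Hence the space-time average of $\EE_N|r_x-c_x|$ tends to $0$. It follows that the measures $\EE_NR_N$ are tight, and that their limit points are shift invariant and solve the martingale problem of the heat bath dynamics on $\Z^d$. This problem is well posed [Li, Section I.6]. A limit point is therefore a stationary heat bath process with a translation invariant marginal. By Holley's theorem [Li, Theorem IV.5.12] that marginal is a Gibbs measure, so the limit point belongs to $\mathcal S$.

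Any limit in law of $R_N$ is thus a random shift invariant measure whose mean is in $\mathcal S$. Since $\bP_\pm$ are ergodic, it belongs to $\mathcal S$ almost surely. This proves (i).

If an event $\{\dist(R_N,\mathcal S)>\eps\}$ had probability at least $e^{-CN^d}$ along a subsequence, the conditioned laws would contradict (i). Letting $\eps$ tend to $0$ slowly gives (ii).
\end{proof}

\subsection{Prescribing the phases}

A \emph{pattern} is a function $s:[0,T]\times\T^d\to\{+,-\}$ that is constant on the cells of a finite regular grid.

\begin{prop}\label{pattern}
For every pattern $s$ there are laws $\PP_N^{\rm sp}$ with $H(\PP_N^{\rm sp};\Q_N^{\rm sp})=o(N^d)$ such that, for every continuous function $\phi(t,u)$ and every observable $G$,
\[
\EE_N^{\rm sp}\int\phi\,G^N\longrightarrow\int\phi(t,u)\,\bE_{s(t,u)}[G]\,dt\,du .
\]
\end{prop}

\begin{proof}
Consider laws with entropy $O(N^d)$, and the law of $(t,u,\vartheta_{N^2t,\lfloor Nu\rfloor}\sigma)$ when $(t,u)$ is uniform. By Proposition \ref{loceq} these laws are tight. In any limit, the conditional laws given $(t,u)$ are shift invariant and their average is in $\mathcal S$. They therefore have the form
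\begin{equation}\label{mix}
(1-w(t,u))\,\bP_{s(t,u)}+w(t,u)\,\bP_{-s(t,u)},\qquad 0\le w\le1 .
\end{equation}
If $m_*=0$ we can take $\PP_N^{\rm sp}=\Q_N^{\rm sp}$. Otherwise, by a diagonal argument, it is enough to make $\limsup N^{-d}H$ and $\int w$ arbitrarily small. Constants below may depend on the pattern.

\smallskip\noindent\emph{Step 1: a measure with the right phases.}
Consider one time interval of the grid, on which $s=s(u)$. Let $m_\ell(x)$ be the average spin in the box of side $\ell$ at $x$. Let $\psi(r)$ be $2r/m_*$ truncated to $[-1,1]$, and let $\eps_\ell=\mu^+(m_\ell\le3m_*/4)$, which tends to $0$ as $\ell\to\infty$. For $K\ge1$ put
\[
\Phi(\sigma)=\sum_xs(x/N)\,\psi(m_\ell(x)),\qquad\nu=Z^{-1}e^{K\Phi/N}\mu_N .
\]
Clearly $H(\nu;\mu_N)\le2KN^{d-1}$. Let $\nu^0$ be the product, over the cells of the grid, of the marginals of $\mu^+$ or $\mu^-$ prescribed by $s$. Then $H(\nu^0;\mu_N)\le CN^{d-1}$, and $\nu^0(\Phi)\ge(1-2\eps_\ell-o(1))N^d$. Since
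\[
\tfrac KN\,\nu(\Phi)\ge\log Z\ge\tfrac KN\,\nu^0(\Phi)-H(\nu^0;\mu_N),
\]
we get
\begin{equation}\label{Phi}
N^{-d}\nu(\Phi)\ge1-2\eps_\ell-C/K-o(1).
\end{equation}

\noindent\emph{Step 2: holding the phases.}
The dynamics with rates $c_x\exp(\frac K{2N}(\Phi(\sigma^x)-\Phi(\sigma)))$ is reversible for $\nu$. For large $\ell$, a flip changes $\psi(m_\ell(y))$ only if $|m_\ell(y)|\le3m_*/4$. Thus $|\Phi(\sigma^x)-\Phi(\sigma)|$ is at most $C$ times the fraction of the boxes containing $x$ for which this occurs. Started from $\nu$, this dynamics therefore has a relative entropy per unit of macroscopic time at most
\[
CN^2\,\frac{K^2}{N^2}\sum_x\nu\big(|\Phi(\sigma^x)-\Phi(\sigma)|^2\big)\le CK^2\sum_y\nu\big(|m_\ell(y)|\le3m_*/4\big).
\]
The single-site conditional probabilities of $\nu$ and $\mu_N$ differ by $O(K/N)$. So every local limit of the spatial average of $\nu$ is a translation invariant Gibbs measure, hence a mixture of $\mu^\pm$. The right-hand side is therefore at most $CK^2(\eps_\ell+o(1))N^d$.

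\smallskip\noindent\emph{Step 3: changing the phases.}
Fix $\delta>0$ and take $\tau_0$ from Theorem \ref{kernel}. At the start of each time interval of the grid, let $\sigma$ be the current configuration, and draw $\sigma'$ independently from the measure $\nu$ of that interval. Run the bridge of the original dynamics from $\sigma$ to $\sigma'$ for the microscopic time $\tau_0$. The relative entropy of this move is
\[
\sum_{\sigma'}\nu(\sigma')\log\frac{\nu(\sigma')}{P^N_{\tau_0}(\sigma,\sigma')}\le H(\nu;\mu_N)+\delta N^d .
\]
For the rest of the interval, run the dynamics of Step 2.

The resulting law satisfies $\limsup N^{-d}H\le C(\delta+K^2\eps_\ell)$. By (\ref{mix}) and (\ref{Phi}),
\[
\mu^+(\psi(m_\ell))\int(1-2w)\ge T(1-2\eps_\ell-C/K),
\]
so that $\int w\le C(\eps_\ell+1/K)$. We choose $K$ large, then $\ell$ large and $\delta$ small.
\end{proof}

\section{Large deviations for the exclusion process}

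\subsection{Correctors and laminates}

In the next lemma, a family of correctors is called linear if its potentials $(h,S)$ depend linearly on the parameter.

\begin{lem}\label{corr}
We have $(\bE_\pm a^{-1})^{-1}\le A_\pm\le\bE_\pm a$. For every $\delta>0$, the following hold with correctors that are the same for both signs $s=\pm$.

(a) There are elementary correctors $Y^z$, linear in $z\in\R^{2d}$, such that
\[
\bE_sL_a(z+Y^z)\le L_s(z)+\delta|z|^2 .
\]

(b) There are elementary correctors $(U^e,k^e)$, linear in $e\in\R^d$, and a local function $\hat A$ of $\omega_0$ with values in $\{A_+,A_-\}$, such that for all unit vectors $e$
\begin{gather*}
\bE_s|\hat A-A_s|^2\le\delta^2,\qquad\bE_s|a(e+U^e)-k^e-\hat Ae|^2\le\delta^2,\\
\big|\bE_s[(e+U^e)\cdot a(e+U^e)-e\cdot\hat Ae]\big|\le\delta .
\end{gather*}
\end{lem}

\begin{proof}
Let $\bP=\frac12(\bP_++\bP_-)$, and let $\mathcal V$ be the closure of the elementary correctors in $L^2(\bP;\R^{2d})$. Let $\sJ(p,j)=(j,p)$, and let $\mathcal I$ be the space of shift invariant fields, that is, fields constant in each phase. We claim that
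\begin{equation}\label{hodge}
\mathcal V^\perp=\sJ\mathcal V\oplus\mathcal I .
\end{equation}
By the spectral theorem, the shifts act as multiplication by $e^{\mathrm i(\varpi\tau+\xi\cdot x)}$. The algebra $\mathcal C$ is dense and shift invariant, so it is a core for $\partial_\tau$. Hence $\mathcal V$ consists of the fields whose component at the frequency $(\varpi,\xi)$ lies in the range of the symbol of $\Gamma$. With $g_m=e^{\mathrm i\xi_m}-1$, this range is
\begin{itemize}
\item $\{0\}$ if $(\varpi,\xi)=0$;
\item $\{(0,k):k\in\mathbb C^d\}$ if $\xi=0$ and $\varpi\ne0$;
\item $\{(vg,k):v\in\mathbb C,\ \mathrm i\varpi v=\sum_m\bar g_mk_m\}$ if $\xi\ne0$.
\end{itemize}
In the last two cases it has dimension $d$ and is orthogonal to its image under $\sJ$. This proves (\ref{hodge}). It also shows that $\mathcal V$ is stable under multiplication by the indicator of a phase. We may therefore minimize in each phase separately, and approximate both minimizers by a single elementary corrector.

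Fix a phase and let $\mathbf a={\rm diag}(a,a^{-1})$. Write the minimum of $\bE[Z\cdot\mathbf aZ]$ over $Z\in z+\mathcal V$ as $z\cdot\mathbf Mz$. The minimizer is characterized by $\mathbf aZ\perp\mathcal V$, and $\bE[\mathbf aZ]=\mathbf Mz$. Time reversal acts on $\mathcal V$ by $(U,k)\mapsto(U,-k)$, so $\mathbf M={\rm diag}(A,B)$, where $A$ is the matrix (\ref{Apm}).

By (\ref{hodge}), $Z'=\sJ\mathbf aZ$ belongs to $\sJ\mathbf Mz+\mathcal V$, and $\mathbf aZ'=\sJ Z\perp\mathcal V$. So $Z'$ is the minimizer for $\sJ\mathbf Mz$. Taking the mean of $\mathbf aZ'$ gives $\mathbf M\sJ\mathbf M=\sJ$, that is, $B=A^{-1}$. The trial field $Z=z$ gives $A\le\bE a$ and $A^{-1}\le\bE a^{-1}$.

By (\ref{hodge}) again, $\bE q(Z)=q(z)$. The minimizer $Z=(Z_1,Z_2)$ for $z=(p,j)$ therefore satisfies
\[
\bE L_a(Z_1,\pm Z_2)=L_A(p,\pm j).
\]
The upper sign gives (a), after approximating the minimizers for the vectors of a basis. For $z=(e,Ae)$ the lower sign gives $Z_2=aZ_1$. Writing $Z=(e+U,Ae+k)$, we obtain $a(e+U)-k=Ae$ and $\bE[Z_1\cdot aZ_1]=\bE q(Z)=e\cdot Ae$. This gives (b), if we let $\hat A$ be determined by the sign of the magnetization in a large box.
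\end{proof}

\begin{lem}\label{lam}
(a) $L(z)$ is the minimum of $\theta L_+(z_+)+(1-\theta)L_-(z_-)$ over all $\theta\in[0,1]$ and $z_\pm$ such that $\theta z_++(1-\theta)z_-=z$ and $q(z_+-z_-)=0$.

(b) Let $\nu$ be a probability measure on $\R^{2d}$ with finite second moment and mean $z$. If $\int q\,d\nu=q(z)$, then $\int\min(L_+,L_-)\,d\nu\ge L(z)$.
\end{lem}

\begin{proof}
(a) Since $d\ge2$, the condition $q(z_+-z_-)=0$ means that $p_+-p_-\parallel n$ and $j_+-j_-\perp n$ for some unit vector $n$. Fix $\theta$ and $n$. The average of $q(z_\pm)$ is then $q(z)$. A minimization in one variable shows that the smallest average of $p_\pm\cdot A_\pm p_\pm$ is $p\cdot A(\theta,n)p$. By Legendre duality, the smallest average of $j_\pm\cdot A_\pm^{-1}j_\pm$ is $j\cdot A(\theta,n)^{-1}j$. So the minimum at fixed $(\theta,n)$ is $L_{A(\theta,n)}(z)$.

(b) Both sides are continuous in $A_\pm$, so we may assume that $\Delta$ is invertible. We may also assume $z\ne0$. Split $\R^{2d}$ according to which of $L_\pm$ is smaller. Let $\theta$ and $1-\theta$ be the masses of the two parts, and $z_\pm$ their means. Put
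\begin{align*}
F&=\theta L_+(z_+)+(1-\theta)L_-(z_-),\\
Q&=\theta q(z_+)+(1-\theta)q(z_-)-q(z)=\theta(1-\theta)\,q(z_+-z_-).
\end{align*}
The fluctuation of $\nu$ around the means $z_\pm$ has average $q$ equal to $-Q$. Since $L_\pm$ are quadratic forms with $L_\pm\ge\max(0,q)$,
\[
\int\min(L_+,L_-)\,d\nu\ge F+\max(0,-Q).
\]
If $Q=0$, we conclude by (a), or directly when $\theta\in\{0,1\}$.

Suppose $Q>0$. In the variables $\theta\in(0,1)$ and $v=\theta z_+$, we have
\[
F=\frac{L_+(v)}\theta+\frac{L_-(z-v)}{1-\theta},\qquad Q=\frac{q(v)}\theta+\frac{q(z-v)}{1-\theta}-q(z).
\]
So $F$ is convex and $Q$ is continuous. The kernels $\{(p,-A_\pm p)\}$ of $L_\pm$ are complementary, and $q$ is negative definite on each. Choose $v_0\in\ker L_+$ with $z-v_0\in\ker L_-$. Then $F(\cdot,v_0)=0$, and $Q(\theta_0,v_0)<0$ for $\theta_0$ close to one of $0$ and $1$. The segment from $(\theta,v)$ to $(\theta_0,v_0)$ contains a point where $Q=0$, and there $F$ is at most its initial value. By (a), $F\ge L(z)$.

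Suppose $Q<0$. The map $j\mapsto-j$ changes $Q$ to $-Q$, $F$ to $F-Q-q(z)$, and $L(z)$ to $L(z)-q(z)$. The previous case gives $F-Q\ge L(z)$.
\end{proof}

\subsection{Some technical estimates}

Throughout this subsection the spin trajectory $\sigma$ is fixed, and no constant depends on it.

Let $r_x(t)$ and $w_b(t)$ be continuously differentiable in time, and let $p=N\D r$. Assume that
\begin{equation}\label{latpath}
\partial_tr+N\D\!\cdot\! w=0,\qquad c\le r\le1-c,\qquad|p|+|w|\le C .
\end{equation}
Let $\gamma_t$ be the product measure with means $r_x(t)$. The \emph{driven process} associated with $(r,w)$ starts from $\gamma_0$. Its particles jump from $x$ to $y$ at rate $N^2a_b(1+E_b/N)$, and from $y$ to $x$ at rate $N^2a_b(1-E_b/N)$, where
\begin{equation}\label{drive}
E_b=\frac{w_b+a_bp_b}{a_b\,(r_x+r_y-2r_xr_y)} .
\end{equation}
Let $f_b^+$ and $f_b^-$ be the indicators of $(\eta_x,\eta_y)=(1,0)$ and of $(\eta_x,\eta_y)=(0,1)$, divided by their $\gamma_t$-probabilities. Put
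\[
f_b=\tfrac12(f^+_b+f^-_b),\qquad\bar\eta_x=\frac{\eta_x-r_x}{\chi(r_x)},\qquad V_t=\frac12\sum_bp_bw_b\,\bar\eta_x\bar\eta_y .
\]

\begin{lem}\label{FK}
Let $G$ be a lattice vector field with $|G_b|\le N$, and let $F\ge0$. For large $N$, the driven process satisfies
\begin{multline*}
\EE\Big[F(\eta(t))\exp\Big\{\frac1N\sum_bG_bJ_b(t)-\int_0^t\Big(V_{t'}+\sum_b(G_bw_b+CG_b^2)f_b\Big)dt'\Big\}\Big]\\
\le\|F\|_{L^2(\gamma_t)} .
\end{multline*}
\end{lem}

\begin{proof}
Write the left-hand side as $\int Fg_t\,d\gamma_t$. Since $g_0=1$, it is enough to show that $\int g_t^2\,d\gamma_t$ is nonincreasing. Let $W$ be the integrand in the exponent. By the Feynman--Kac formula, half the derivative of $\int g_t^2d\gamma_t$ is
\begin{equation}\label{FKder}
\int g\,\mathcal L^Gg\,d\gamma-\int g^2\big(W+\tfrac12\partial_t\log\gamma\big)d\gamma .
\end{equation}
Here $\mathcal L^G$ is the generator, with each jump across $b$ weighted by $e^{\pm\lambda}$, $\lambda=G_b/N$.

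Let $\phi^\pm=O(N^2)$ be the two one-way fluxes across $b$ under $\gamma$. The choice (\ref{drive}) gives $\phi^+-\phi^-=Nw_b$. Fix the other sites, and let $g_+$ and $g_-$ be the values of $g$ at $(1,0)$ and $(0,1)$. The contribution of $b$ to the first term of (\ref{FKder}) is the average over the other sites of
\begin{multline*}
(\phi^+e^\lambda+\phi^-e^{-\lambda})g_+g_--\phi^+g_+^2-\phi^-g_-^2\\
\le\tfrac12Nw_b(g_-^2-g_+^2)+\tfrac12(G_bw_b+CG_b^2)(g_+^2+g_-^2),
\end{multline*}
where we used $2g_+g_-\le g_+^2+g_-^2$. The average of the right-hand side is
\[
\int g^2\Big(\tfrac12Nw_b(f_b^--f_b^+)+(G_bw_b+CG_b^2)f_b\Big)d\gamma .
\]
Now $f_b^--f_b^+=\bar\eta_y-\bar\eta_x+(r_y-r_x)\bar\eta_x\bar\eta_y$. Also $\partial_t\log\gamma=\sum_bNw_b(\bar\eta_y-\bar\eta_x)$, by (\ref{latpath}). So (\ref{FKder}) is nonpositive.
\end{proof}

\begin{lem}\label{tight}
For every $\eps>0$, uniformly in $\sigma$ and in lattice fields with $|G_b|\le1$,
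\[
\lim_{\delta\to0}\limsup_NN^{-d}\log\Q^\sigma_N\Big(\sup_{|t-t'|\le\delta}|\langle J^N_t-J^N_{t'},G\rangle|>\eps\Big)=-\infty .
\]
Consequently $X^N$ is exponentially tight, uniformly in $\sigma$. Laws with relative entropy $O(N^d)$ are tight, and their limits are carried by continuous paths.
\end{lem}

\begin{proof}
For $r=1/2$ and $w=0$, the driven process is the original one started from the uniform measure. Apply Lemma \ref{FK} with the field $\lambda G$. For any deterministic initial configuration and any $0<\lambda\le N$,
\[
\PP\big(|\langle J^N_t,G\rangle|>\eps\big)\le2^{N^d+1}\exp\big(-N^d(\lambda\eps-C\lambda^2t)\big).
\]
Given $K$, a suitable choice of $\lambda$ and then of $\delta$ makes this at most $e^{-KN^d}$ for $t\le\delta$. The same bound holds from any starting time. By the strong Markov property, $\sup_{t\le\delta}|\langle J_t^N,G\rangle|$ exceeds $2\eps$ with probability at most $2e^{-KN^d}$. Cutting $[0,T]$ into intervals of length $\delta$ gives the estimate.

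The increments of $\pi^N$ against a smooth function are increments of $J^N$ against its bounded discrete gradient. Exponential tightness follows by the usual criterion [FK, Chapter 4]. The last claim follows from the entropy inequality.
\end{proof}

\begin{lem}\label{block}
Let $\PP$ be a law with $H(\PP;\Q_N^\sigma)\le CN^d$, and let $\nu_t$ be its marginals. Put $\mathcal F_b(t)=\sum_\eta\big(\sqrt{\nu_t(\eta^b)}-\sqrt{\nu_t(\eta)}\big)^2$. Then
\begin{equation}\label{fisher}
N^2\sum_b\int_0^T\mathcal F_b\,dt\le CN^d,\qquad|\nu_t(\eta_x)-\nu_t(\eta_y)|\le2\sqrt{\mathcal F_b}.
\end{equation}
If $\Lambda$ is a box containing $b$, $\eta^\Lambda$ is the average of $\eta$ in $\Lambda$, and $r\in[0,1]$, then
\begin{equation}\label{oneblock}
\big|\nu_t\big[(\eta_x-r)(\eta_y-r)-(\eta^\Lambda-r)^2\big]\big|\le\frac C{|\Lambda|}+C_\Lambda\sum_{b'\subset\Lambda}\sqrt{\mathcal F_{b'}} .
\end{equation}
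\end{lem}

\begin{proof}
The entropy of $\PP$ relative to the process started from the uniform measure is also $O(N^d)$. The generator $\mathcal L_t$ of that process is symmetric. Let $g_t=(\nu_t+\eps)^{1/2}$ and $W_t=-\mathcal L_tg_t/g_t$. The operator $\mathcal L_t+W_t$ has the positive eigenfunction $g_t$ with eigenvalue $0$, so its largest eigenvalue is $0$. By the Feynman--Kac formula, $\exp\int W_t\,dt$ has equilibrium expectation at most $1$. The entropy inequality gives $\int\nu_t(W_t)\,dt\le CN^d$. Letting $\eps\to0$ gives the first bound.

Exchanging the ends of $b$ changes $\nu_t$ by at most $2\sqrt{\mathcal F_b}$ in $\ell^1$, which gives the second bound. It also shows that $\nu_t$ is within $C_\Lambda\sum_{b'\subset\Lambda}\sqrt{\mathcal F_{b'}}$ of its symmetrization over the permutations of $\Lambda$. For a symmetric law, the left-hand side of (\ref{oneblock}) is at most $C/|\Lambda|$.
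\end{proof}

\subsection{The lower bound for the entropy}

\begin{prop}\label{liminf}
Let $\sigma^N$ be spin trajectories with $\dist(R_N(\sigma^N),\mathcal S)\to0$. Let $B_N$ be balls in $\mathcal X$ centred at $X=(\rho,J)$, with radii tending to $0$. Then
\[
\liminf_N\ -N^{-d}\log\Q_N^{\sigma^N}(X^N\in B_N)\ge I(X).
\]
If $R_N(\sigma^N)\to\bP_+$, the same holds with $L$ replaced by $L_+$.
\end{prop}

\begin{proof}
Let $\PP_N$ be $\Q_N^{\sigma^N}$ conditioned on $\{X^N\in B_N\}$. The quantity to be bounded is $\mathcal H_N=N^{-d}H(\PP_N;\Q_N^{\sigma^N})$. Passing to a subsequence, we may assume that it has a finite limit. The hypothesis on $\sigma^N$ is used only through
\begin{equation}\label{obs}
\limsup_N\int G^N\le T\max_{s=\pm}\bE_sG\qquad\text{for every observable }G .
\end{equation}
From now on we omit the superscript $N$ on observables.

\smallskip\noindent\emph{Step 1: the mean fields.}
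Put
\[
\rho^N_x=\EE_N\eta_x,\quad p^N=N\D\rho^N,\quad j^N_b=\frac1N\frac d{dt}\EE_NJ_b,\quad\chi^N_b=\tfrac12\EE_N(\eta_x-\eta_y)^2 .
\]
Then $\partial_t\rho^N+N\D\!\cdot\! j^N=0$. By (\ref{fisher}), $\|p^N\|_2\le C$. Since $\rho^N_t\rightharpoonup\rho_t$ for almost every $t$, it follows that $\rho^N\to\rho$ in $L^2$ and $p^N\rightharpoonup\nabla\rho$ in $L^2$. Apply (\ref{oneblock}) with $r=\rho^N_x$, and let $N$ and then $|\Lambda|$ tend to infinity. This gives, for each direction $i$,
\begin{equation}\label{chi}
\int\big(\chi^N_i-\chi(\rho)\big)_+\longrightarrow0 .
\end{equation}

Let $\mathcal H_N^0$ be $N^{-d}$ times the relative entropy at time $0$. Testing against linear functions of $\eta(0)$ gives $\liminf\mathcal H_N^0\ge I_0(\rho_0)$. Let $E_b(t)$ be a bounded deterministic field. The entropy inequality, applied to the exponential martingale of $N^{-1}\sum_b\int E_b\,dJ_b$, gives
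\begin{equation}\label{dual}
\mathcal H_N-\mathcal H^0_N\ge\int\sum_i\Big[E_ij^N_i+a_ip^N_iN\sinh\frac{E_i}N-2a_i\chi_i^NN^2\Big(\cosh\frac{E_i}N-1\Big)\Big].
\end{equation}
Take $E_i=\lambda\,{\rm sign}(j_i^N)\min(|j_i^N|,N)$ with $\lambda$ small. We find $\int\min(|j^N|^2,N|j^N|)\le C$, so that
\begin{equation}\label{split}
j^N=j'+j'',\qquad\|j'\|_2\le C,\qquad\|j''\|_1\le C/N .
\end{equation}
Along a subsequence, $j^N$ converges weakly in $L^1$ to some $j\in L^2$. Passing to the limit in the means at the continuity times of $X$ and at $T$ shows that $X$ is admissible with current $j$.

If the field $E$ is bounded independently of $N$, then (\ref{dual}) and (\ref{chi}) give
\begin{equation}\label{dual2}
\mathcal H_N-\mathcal H_N^0\ge\int\big[E\cdot(j^N+ap^N)-\chi(\rho)\,E\cdot aE\big]-o(1),
\end{equation}
where the error depends on $E$ only through its bound.

\smallskip\noindent\emph{Step 2: homogenization within the phases.}
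Extend $\rho^N$ evenly and $j^N$ oddly across $t=0$ and $t=T$. They then solve the continuity equation on the torus $(\R/2T\Z)\times\T^d$.

Fix $R$, $\delta$ and $\ell$. Let $K$ be an even, smooth, compactly supported probability density, rescaled to have width $\ell^2/N^2$ in time and $\ell/N$ in space. Let $e(t,u)$ be any measurable field with $|e|\le R$ that vanishes for $t\notin[1/N,T-1/N]$. We call an error \emph{negligible} if it tends to $0$, uniformly in $e$, when $N\to\infty$, then $\ell\to\infty$, then $\delta\to0$.

Let $\bar e=K*e$, turned into a lattice field by averaging over cells. Its microscopic space and time derivatives are $O(R/\ell)$. Let $(h^m,S^m)$ be the potentials of the corrector of Lemma \ref{corr}(b) for the $m$-th basis vector. Define lattice fields by
\[
(U,k)=\Gamma\Big(\sum_m\bar e_mh^m,\ \sum_m\bar e_mS^m\Big).
\]
By the Leibniz rule, $(U,k)=(U^{\bar e},k^{\bar e})+O(C_\delta R/\ell)$. Summation by parts and the continuity equation give the exact identity
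\[
\int\big(j^N\cdot U+p^N\cdot k\big)=0 .
\]
We use (\ref{dual2}) with $E=\bar e+U$.

The linear term equals $\int[\,j^N\cdot\bar e+p^N\cdot(aE-k)]$. By Lemma \ref{corr}(b) and (\ref{obs}), $\|aE-k-\hat A\bar e\|_2$ is negligible. For each fixed shift $\vartheta$ we have $\bE_s|\hat A\circ\vartheta-\hat A|^2\le4\delta^2$. So $\|\hat A\bar e-K*(\hat Ae)\|_2$ is negligible as well. Since $p^N$ is bounded in $L^2$, the linear term is
\[
\int e\cdot\big(K*j^N+\hat A\,K*p^N\big)
\]
up to a negligible error.

In the quadratic term, $E\cdot aE-\bar e\cdot\hat A\bar e$ equals $\sum\bar e_m\bar e_{m'}G_{mm'}+O(C_\delta R^2/\ell)$, where the $G_{mm'}$ are observables with $|\bE_sG_{mm'}|\le C\delta$. Replace each $G_{mm'}$ by its average over a microscopic space-time box of side $\ell'$. This changes the integral against $\chi(\rho)$ by $O(C_\delta R^2\ell'/\ell)+o(1)$. For $\ell'$ large, depending only on $\delta$, the ergodic theorem and (\ref{obs}) bound the limiting $L^1$ norm of these averages by $C\delta$. So we may replace $E\cdot aE$ by $\bar e\cdot\hat A\bar e$. By Jensen's inequality and the shift estimate for $\hat A$ used above, $\int\chi(\rho)\,\bar e\cdot\hat A\bar e$ exceeds $\int\chi(\rho)\,e\cdot\hat Ae$ by at most a negligible amount.

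We now pass to smooth fields. Let $\lambda_i$ be the uniform probability measure on the segment $[0,e_i/N]$, and put
\[
\rho^\sharp=K*\lambda_1*\dots*\lambda_d*\rho^N,\qquad j^\sharp_i=K*\lambda_1*\dots*\lambda_d*\lambda_i*j^N_i .
\]
Since $\partial_i(\lambda_i*f)=N(f-f(\cdot-e_i/N))$, we have $\partial_t\rho^\sharp+\dv j^\sharp=0$ exactly. The components of $\nabla\rho^\sharp$ and $j^\sharp$ are convolutions of those of $p^N$ and $j^N$ with averages of translates of $K$ by $O(1/N)$. They therefore differ from $K*p^N$ and $K*j^N$ by $O(1/\ell)$ in $L^1$.

Define
\[
L^R(\rho;p,j)=\min_{s=\pm}\ \max_{|e|\le R}\big\{e\cdot(j+A_sp)-\chi(\rho)\,e\cdot A_se\big\}.
\]
This function is nonnegative and $CR$-Lipschitz in $(p,j)$. As $R\to\infty$ it increases to $\min(L_+,L_-)/\chi(\rho)$. Optimizing over $e$ pointwise, we have proved that
\[
\mathcal H_N-\mathcal H^0_N\ge\int L^R(\rho;\nabla\rho^\sharp,j^\sharp)-\text{(negligible)} .
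\]
The two time layers of width $1/N$ contribute $o(1)$, by (\ref{split}). Now let $R$, $1/\delta$ and $\ell$ tend to infinity slowly with $N$, with $\ell\le\log N$. By monotonicity in $R$, we obtain one sequence $(\rho^\sharp,j^\sharp)$ such that
\begin{equation}\label{meso}
\liminf(\mathcal H_N-\mathcal H_N^0)\ge\liminf\int L^R(\rho;\nabla\rho^\sharp,j^\sharp)\qquad\text{for every fixed }R .
\end{equation}
Moreover $(\nabla\rho^\sharp,j^\sharp)\rightharpoonup(\nabla\rho,j)$. We may pass to a subsequence along which the left-hand side converges, and we may do so again below.

\smallskip\noindent\emph{Step 3: removing concentrations.}
Put $v=j^\sharp+\nabla\rho^\sharp$. Then $\partial_t\rho^\sharp-\dv\nabla\rho^\sharp=-\dv v$, so $\nabla\rho^\sharp=\mathcal Tv$, where $\mathcal T$ is the Fourier multiplier $\xi\otimes\xi/(\mathrm i\varpi+|\xi|^2)$ on the space-time torus. By maximal regularity for the heat equation, $\mathcal T$ is bounded on $L^r$ for $1<r<\infty$.

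Take $r=1+1/(2d+4)$. Then $\|K\|_r\le CN^{1/2}$. By (\ref{split}), $v=v'+v''$ with $\|v'\|_2\le C$ and $\|v''\|_r\to0$. By the truncation lemma of [FMP], along a subsequence there are levels $K_N\to\infty$ such that the functions $\tilde v=v'\mathbf 1_{|v'|\le K_N}$ have equi-integrable squares. Note that $\|v-\tilde v\|_r\to0$.

Let $\tilde\rho$ be the periodic solution of $\partial_t\tilde\rho-\dv\nabla\tilde\rho=-\dv\tilde v$ with zero spatial mean, and let $\tilde\jmath=\tilde v-\nabla\tilde\rho$. Then:
\begin{itemize}
\item $\partial_t\tilde\rho+\dv\tilde\jmath=0$;
\item $(\nabla\tilde\rho,\tilde\jmath)-(\nabla\rho^\sharp,j^\sharp)\to0$ in $L^r$;
\item $|\nabla\tilde\rho|^2+|\tilde\jmath|^2$ is equi-integrable, because $\mathcal T$ is bounded on $L^2$ and on $L^4$;
\item $\tilde\rho$ converges strongly in $L^2$, because the multiplier $\tilde v\mapsto\tilde\rho$ vanishes at infinity.
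\end{itemize}
For every smooth $\phi$ we have, on the space-time torus,
\[
\int\phi\,\nabla\tilde\rho\cdot\tilde\jmath=-\int\tilde\rho\,\tilde\jmath\cdot\nabla\phi-\frac12\int\tilde\rho^2\,\partial_t\phi .
\]
The right-hand side passes to the limit, and the same identity holds for the limiting fields. Hence $\nabla\tilde\rho\cdot\tilde\jmath\rightharpoonup\nabla\rho\cdot j$.

\smallskip\noindent\emph{Step 4: conclusion.}
Let $\nu_{t,u}$ be a Young measure of $(\nabla\tilde\rho,\tilde\jmath)$. By Step 3, for almost every $(t,u)$ it has a finite second moment, its mean is $(\nabla\rho,j)$, and $\int q\,d\nu_{t,u}=\nabla\rho\cdot j$. Since $L^R$ is Lipschitz, the right-hand side of (\ref{meso}) equals $\iint L^R\,d\nu_{t,u}$ along our subsequence. Let $R\to\infty$ and apply Lemma \ref{lam}(b). This gives $\liminf\mathcal H_N\ge I(X)$.

If $R_N(\sigma^N)\to\bP_+$, only $s=+$ occurs in (\ref{obs}). We then take $\hat A=A_+$ and repeat the proof with $A_-$ replaced by $A_+$.
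\end{proof}

\subsection{The recovery sequence}

We call an admissible path \emph{smooth} if $\rho$ and $j$ are smooth on $[0,T]\times\T^d$ and $0<\rho<1$. For a smooth path and a pattern $s$, put
\[
I_s(X)=I_0(\rho_0)+\int\frac{L_{s(t,u)}(\nabla\rho,j)}{\chi(\rho)} .
\]

\begin{prop}\label{limsup}
If $X$ is smooth, $s$ is a pattern and $O$ is a neighbourhood of $X$, then
\[
\liminf_NN^{-d}\log\Q_N(X^N\in O)\ge-I_s(X).
\]
\end{prop}

\begin{proof}
By the entropy inequality, it is enough to construct, for each $\delta>0$, laws $\PP_N$ under which $X^N\to X$ in probability and $\limsup N^{-d}H(\PP_N;\Q_N)\le I_s(X)+C\delta$. We draw the whole spin trajectory from the law $\PP_N^{\rm sp}$ of Proposition \ref{pattern}. Given $\sigma$, we run a driven process, which we now define.

\smallskip\noindent\emph{Step 1: the lattice path.}
Let $r^0_x$ be the average of $\rho$ over the cell of $x$. Let $w^0_b$ be the average of $j_i$ over the face between the cells of $x$ and $x+e_i$. These satisfy the lattice continuity equation. Put $z(t,u)=(\nabla\rho,j)$, and let $(h^z,S^z)$ be the potentials of the corrector $Y^z$ of Lemma \ref{corr}(a). Let $h(t,x)$ and $S(t,x)$ be the values of $h^{z(t,x/N)}$ and $S^{z(t,x/N)}$ at $\vartheta_{N^2t,x}\sigma$. Define
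\[
r=r^0+N^{-1}\D\!\cdot\! h,\qquad w=w^0-\partial_\tau h+\D\!\cdot\! S .
\]
Then (\ref{latpath}) holds for large $N$. Uniformly in $\sigma$,
\begin{equation}\label{twoscale}
r=\rho+O(1/N),\qquad(p,w)=z+Y^z+O(1/N).
\end{equation}
Integration by parts shows that $\int_0^t\langle w,G\rangle\to\int_0^t\langle j,G\rangle$ for every smooth $G$. Let $\PP^\sigma_N$ be the driven process associated with $(r,w)$, with marginals $\nu_t$. The field (\ref{drive}) is bounded, so $H(\PP_N^\sigma;\Q_N^\sigma)\le CN^d$ and Lemma \ref{block} applies. All the estimates in Steps 2 and 3 are uniform in $\sigma$.

\smallskip\noindent\emph{Step 2: the density.}
Apply Lemma \ref{FK} with $G=0$ and $F=(\nu_t/\gamma_t)^{1/2}$. Jensen's inequality gives
\[
H(\nu_t;\gamma_t)\le2\int_0^t\nu_{t'}(V_{t'})\,dt'\le C\int_0^t\sum_b|\nu_{t'}(\bar\eta_x\bar\eta_y)|\,dt' .
\]
Let $\Lambda_x=x+\Lambda$ be a box centred at $x$. By (\ref{fisher}) and (\ref{oneblock}), the right-hand side is at most
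\[
C\int_0^t\sum_x\nu_{t'}\big[(\eta^{\Lambda_x}-r^{\Lambda_x})^2\big]dt'+CN^d/|\Lambda|+C_\Lambda N^{d-1}.
\]
Under $\gamma_t$, the variables $|\Lambda|^{1/2}(\eta^{\Lambda_x}-r^{\Lambda_x})$ are uniformly sub-Gaussian, and disjoint boxes are independent. The entropy inequality and H\"older's inequality therefore bound the integrand by $CH(\nu_{t'};\gamma_{t'})+CN^d/|\Lambda|$, with $C$ independent of $\Lambda$. Gronwall's lemma gives $\sup_tH(\nu_t;\gamma_t)=o(N^d)$.

Consequently, if $F_b$ are uniformly bounded functions of $(\eta_x,\eta_y)$, then
\begin{equation}\label{lln}
N^{-d}\sum_b\big(F_b-\gamma_t(F_b)\big)\longrightarrow0\quad\text{in }L^1(\nu_t),\text{ uniformly in }t .
\end{equation}
In particular $\pi^N_t\to\rho_t$ in probability.

\smallskip\noindent\emph{Step 3: the current.}
Let $G$ be smooth and $\lambda\in\R$. Apply Lemma \ref{FK} with $F=1$ and the field $\lambda G$. We have $\gamma_t(V_t)=0$ and $\gamma_t(f_b)=1$. By Markov's inequality and (\ref{lln}), with probability tending to $1$,
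\[
\lambda\langle J^N_t,G\rangle\le\lambda\int_0^t\langle j,G\rangle\,dt'+C\lambda^2+o(1).
\]
Letting $\lambda\to0$ from both sides shows that $J_t^N\to J_t$ in probability. With Lemma \ref{tight}, this gives $X^N\to X$ in probability.

\smallskip\noindent\emph{Step 4: the cost.}
The relative entropy of the driven process increases at the mean rate
\[
\sum_bN^2a_b\,\nu_t\big[\eta_x(1-\eta_y)\Psi(1+E_b/N)+\eta_y(1-\eta_x)\Psi(1-E_b/N)\big].
\]
By (\ref{lln}), this equals $\sum_ba_b\chi(r_x)E_b^2+o(N^d)$. With (\ref{drive}) and (\ref{twoscale}), we obtain
\[
N^{-d}H(\PP_N^\sigma;\Q_N^\sigma)=I_0(\rho_0)+\int\frac{L_a(z+Y^z)}{\chi(\rho)}+o(1).
\]
The numerator is a quadratic form in $z$ whose coefficients are observables. Take the expectation under $\PP_N^{\rm sp}$. By Proposition \ref{pattern} and Lemma \ref{corr}(a), the limit is at most $I_s(X)+C\delta$. The spins add only $o(N^d)$ to the entropy, which completes the proof.
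\end{proof}

\begin{lem}\label{dense}
If $I(X)<\infty$, there are smooth paths $X_m\to X$ and patterns $s_m$ such that $\limsup_mI_{s_m}(X_m)\le I(X)$.
\end{lem}

\begin{proof}
We make four successive approximations.

First, replace $(\rho,j)$ by $(\eps+(1-2\eps)\rho,(1-2\eps)j)$. Since $L$ is homogeneous of degree two and $\chi$ is concave, the dynamical cost does not increase. The initial cost converges as $\eps\to0$. So we may assume $\eps\le\rho\le1-\eps$.

Second, extend $\rho$ evenly and $j$ oddly in time, and mollify in space and time. Then $(\nabla\rho,j)$ converges in $L^2$. The density converges in $C([0,T];L^2)$, because $\rho\in L^2(H^1)$ and $\partial_t\rho\in L^2(H^{-1})$. The function $L$ is continuous with quadratic growth, so the cost converges. We may thus assume that $X$ is smooth.

Third, cut $[0,T]\times\T^d$ into cubes on which $z=(\nabla\rho,j)$ and $\rho$ are almost constant. In each cube, take $\theta$ and $z_\pm$ optimal in Lemma \ref{lam}(a) for the value of $z$ at the centre. Write $z_+-z_-=(\lambda n,v)$, with $|n|=1$ and $v\perp n$. Let $\phi$ be a smooth cutoff equal to $1$ on most of the cube. Let $g$ be smooth and periodic, with $g''$ close in $L^2$ to the function that equals $1-\theta$ on a fraction $\theta$ of the period and $-\theta$ on the rest. Put
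\[
h=m^{-2}\lambda\,\phi\,g(m\,n\cdot u)\,n,\qquad S=m^{-1}\phi\,g'(m\,n\cdot u)\,(v\otimes n-n\otimes v),
\]
and add $(\dv h,\,-\partial_th+\dv S)$ to $(\rho,j)$. This preserves the continuity equation and the initial profile, and the new paths converge to $X$ as $m\to\infty$. Their gradient and current are
\[
z+\phi\,g''(m\,n\cdot u)\,(z_+-z_-)+O(1/m).
\]
For these smooth paths, $\int\min(L_+,L_-)/\chi$ therefore exceeds the dynamical cost of $X$ by an arbitrarily small amount.

Finally, for a smooth path the two functions $L_\pm(\nabla\rho,j)$ are continuous. A pattern on a fine enough grid realizes their minimum up to an arbitrarily small error.
\end{proof}

\subsection{Proof of the main results}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\underline I(X)$ and $\overline I(X)$ be the limits, as the radius of a ball $B$ centred at $X$ tends to $0$, of the lower and upper limits of $-N^{-d}\log\Q_N(X^N\in B)$. Both functions are lower semicontinuous. With the sets $\mathcal G_N$ of Proposition \ref{loceq},
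\[
\Q_N(X^N\in B)\le\Q_N^{\rm sp}(\mathcal G_N^c)+\sup_{\sigma\in\mathcal G_N}\Q_N^\sigma(X^N\in B).
\]
Proposition \ref{liminf} holds along any subsequence, so a diagonal argument gives $\underline I\ge I$. Proposition \ref{limsup}, Lemma \ref{dense} and lower semicontinuity give $\overline I\le I$. Hence a weak large deviation principle holds with rate function $I$ [DZ, Theorem 4.1.11]. By Lemma \ref{tight}, it is a full principle and $I$ is good [DZ, Lemma 1.2.18].
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
(i) Here, and only here, we use the surface order estimate on the torus: for $\beta>\beta_c$ and $\eps>0$,
\[
\mu_N\big(\big||M|-m_*\big|>\eps\big)\le Ce^{-cN^{d-1}} .
\]
It rests on [Pi] and [B1]; for periodic boundary conditions see [GS] and [T]. It implies that the stationary dynamics changes the sign of $M$ before time $T$ with probability at most $CN^{d+2}e^{-cN^{d-1}}$. The dynamics started from $+1$ dominates the stationary one conditioned on $M(\sigma(0))>0$. So its time-averaged magnetization is at least $m_*-o(1)$ in probability. By Proposition \ref{loceq}, $R_N\to\bP_+$ in probability.

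Along trajectories with $R_N\to\bP_+$, Lemma \ref{tight} and the last statement of Proposition \ref{liminf} show that every limit law of $X^N$ is carried by admissible paths with $\rho_0=\bar\rho$ and $j=-A_+\nabla\rho$. The only such path is $X^+$.

(ii) The first claim follows from the definition of $L$, and the second from the lower bound in Theorem \ref{main}. If $X^+=X^-$, then $\Delta\nabla\rho_t=0$ for all $t>0$, and hence $\Delta\nabla\bar\rho=0$.

(iii) The problem (\ref{Apm}) is invariant under the symmetries of the lattice, so $A_\pm$ are scalar. We have $\bE_\pm a_i=1\pm\kappa m_*$. Also $1/a_i\le(2-a_i)/(1-\kappa^2)$, because $|a_i-1|\le\kappa$. By Lemma \ref{corr},
\[
\alpha_+\ge\frac{1-\kappa^2}{1-\kappa m_*}>1-\kappa m_*\ge\alpha_- .
\]
The middle inequality is equivalent to $\kappa(1+m_*^2)<2m_*$, which holds because $\kappa\le m_*<1$.

(iv) Here $A(\theta,n)=\overline\alpha\,{\rm Id}-(\overline\alpha-\underline\alpha)\,n\otimes n$, so that
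\[
4L_{A(\theta,n)}(p,j)=\overline\alpha|p|^2+\underline\alpha|\hat\jmath|^2+2p\cdot j-(\overline\alpha-\underline\alpha)\big((p\cdot n)^2-(\hat\jmath\cdot n)^2\big).
\]
The maximum over $n$ of the last factor is $\frac12(|p|^2-|\hat\jmath|^2+|p+\hat\jmath||p-\hat\jmath|)$. Substituting gives (\ref{explicit}). The bracket in (\ref{explicit}) vanishes exactly when $(j+\underline\alpha p)\cdot(j+\overline\alpha p)=0$. At $j=-\alpha p$, this product is positive for $\theta=0$, and negative for any $\theta$ such that $\underline\alpha<\alpha<\overline\alpha$. Such a $\theta$ exists. The sign change persists for nearby $(p,j)$, so $L$ vanishes there.
\end{proof}

\section*{Bibliography}
\small
\begin{itemize}
\item[{[ABM]}] S. Armstrong, A. Bordas and J.-C. Mourrat, Quantitative stochastic homogenization and regularity theory of parabolic equations. \textit{Anal. PDE} 11 (2018).
\item[{[ADPZ]}] S. Adams, N. Dirr, M. A. Peletier and J. Zimmer, From a large-deviations principle to the Wasserstein gradient flow: a new micro-macro passage. \textit{Comm. Math. Phys.} 307 (2011).
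\item[{[AGS]}] L. Ambrosio, N. Gigli and G. Savar\'e, \textit{Gradient flows in metric spaces and in the space of probability measures}. Birkh\"auser, 2005.
\item[{[B1]}] T. Bodineau, Slab percolation for the Ising model. \textit{Probab. Theory Related Fields} 132 (2005).
\item[{[B2]}] T. Bodineau, Translation invariant Gibbs states for the Ising model. \textit{Probab. Theory Related Fields} 135 (2006).
\item[{[BDGJL]}] L. Bertini, A. De Sole, D. Gabrielli, G. Jona-Lasinio and C. Landim, Macroscopic fluctuation theory. \textit{Rev. Modern Phys.} 87 (2015).
\item[{[BFG]}] L. Bertini, A. Faggionato and D. Gabrielli, Large deviation principles for nongradient weakly asymmetric stochastic lattice gases. \textit{Ann. Appl. Probab.} 23 (2013).
\item[{[BM]}] T. Bodineau and F. Martinelli, Some new results on the kinetic Ising model in a pure phase. \textit{J. Stat. Phys.} 109 (2002).
\item[{[DFM]}] P. Dondl, T. Frenzel and A. Mielke, A gradient system with a wiggly energy and relaxed EDP-convergence. \textit{ESAIM Control Optim. Calc. Var.} 25 (2019).
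\item[{[DV]}] M. Donsker and S. R. S. Varadhan, Large deviations from a hydrodynamic scaling limit. \textit{Comm. Pure Appl. Math.} 42 (1989).
\item[{[DZ]}] A. Dembo and O. Zeitouni, \textit{Large deviations techniques and applications}. Springer, 2010.
\item[{[Fa]}] M. Fathi, A gradient flow approach to large deviations for diffusion processes. \textit{J. Math. Pures Appl.} 106 (2016).
\item[{[FK]}] J. Feng and T. G. Kurtz, \textit{Large deviations for stochastic processes}. American Mathematical Society, 2006.
\item[{[FMP]}] I. Fonseca, S. M\"uller and P. Pedregal, Analysis of concentration and oscillation effects generated by gradients. \textit{SIAM J. Math. Anal.} 29 (1998).
\item[{[FS]}] M. Fathi and M. Simon, The gradient flow approach to hydrodynamic limits for the simple exclusion process. In \textit{From particle systems to partial differential equations III}, Springer, 2016.
\item[{[GS]}] R. Gheissari and A. Sinclair, Low-temperature Ising dynamics with random initializations. arXiv:2106.11296.
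\item[{[JKO]}] R. Jordan, D. Kinderlehrer and F. Otto, The variational formulation of the Fokker--Planck equation. \textit{SIAM J. Math. Anal.} 29 (1998).
\item[{[JM]}] M. Jara and O. Menezes, Non-equilibrium fluctuations of interacting particle systems. arXiv:1810.09526.
\item[{[KOV]}] C. Kipnis, S. Olla and S. R. S. Varadhan, Hydrodynamics and large deviation for simple exclusion processes. \textit{Comm. Pure Appl. Math.} 42 (1989).
\item[{[KV]}] R. V. Kohn and M. Vogelius, Relaxation of a variational method for impedance computed tomography. \textit{Comm. Pure Appl. Math.} 40 (1987).
\item[{[Li]}] T. M. Liggett, \textit{Interacting particle systems}. Springer, 1985.
\item[{[Ma]}] M. Mariani, A Gamma-convergence approach to large deviations. arXiv:1204.0640.
\item[{[MT]}] F. Murat and L. Tartar, Calculus of variations and homogenization. In \textit{Topics in the mathematical modelling of composite materials}, Birkh\"auser, 1997.
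\item[{[Pe]}] P. Pedregal, Div-curl Young measures and optimal design in any dimension. \textit{Rev. Mat. Complut.} 20 (2007).
\item[{[Pi]}] A. Pisztora, Surface order large deviations for Ising, Potts and percolation models. \textit{Probab. Theory Related Fields} 104 (1996).
\item[{[Q]}] J. Quastel, Large deviations from a hydrodynamic scaling limit for a nongradient system. \textit{Ann. Probab.} 23 (1995).
\item[{[R]}] A. Raoufi, Translation-invariant Gibbs states of the Ising model: general setting. \textit{Ann. Probab.} 48 (2020).
\item[{[RSS]}] F. Redig, E. Saada and F. Sau, Symmetric simple exclusion process in dynamic environment: hydrodynamics. \textit{Electron. J. Probab.} 25 (2020).
\item[{[S]}] S. Serfaty, Gamma-convergence of gradient flows on Hilbert and metric spaces and applications. \textit{Discrete Contin. Dyn. Syst.} 31 (2011).
\item[{[T]}] H. Tasaki, Full macroscopic thermalization and the formation of Schr\"odinger's cats by unitary time evolution in the weakly perturbed Ising model. arXiv:2609.21757.
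\item[{[VY]}] S. R. S. Varadhan and H.-T. Yau, Diffusive limit of lattice gas with mixing conditions. \textit{Asian J. Math.} 1 (1997).
\item[{[Y]}] H.-T. Yau, Relative entropy and hydrodynamics of Ginzburg--Landau models. \textit{Lett. Math. Phys.} 22 (1991).
\end{itemize}

\end{document}
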